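\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\Uni}{\mathrm{U}}
\newcommand{\Oh}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pr}{pr}

\title{Nonlinear Hamiltonian diffeomorphisms of prime order on complex projective space}
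\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a negative answer to the linearization problem for finite groups of symplectomorphisms of complex projective space. For every prime $p\geq5$ and every $N\geq19$, we construct a Hamiltonian diffeomorphism of order $p$ of $\CP^N$, with its Fubini--Study form, which is not conjugate by any symplectomorphism to a projective unitary transformation. It preserves no compatible complex structure, although it is linear outside an arbitrarily small ball. The obstruction is a rank two bundle of Rees on $\CP^5$, which occurs, up to a twist, in the normal bundle of the fixed set.
\end{abstract}

\maketitle

\section{Introduction}

Let $\omega$ be the Fubini--Study form on $\CP^N$. A symplectic action of a compact Lie group on $(\CP^N,\omega)$ is called \emph{linearizable} if a symplectomorphism conjugates it to an action by elements of $\PU(N+1)$. The \emph{linearization problem for finite groups} asks whether every symplectic action of a finite group has this property.

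Several classical results point towards a positive answer. In \cite{gromov}, M.~Gromov proved that the symplectomorphism group of $\CP^2$ retracts onto $\PU(3)$. Effective symplectic actions of an $N$-torus on $\CP^N$ are linearizable by the work of T.~Delzant \cite{delzant}, and so are symplectic circle actions on $\CP^2$ by that of Y.~Karshon \cite{karshon}. W.~Chen obtained linearization theorems for several classes of finite groups acting symplectically on $\CP^2$ and on the four-ball; see his survey \cite{chen}. In every dimension, a finite group that preserves a K\"ahler structure on $\CP^N$ acts linearly in suitable holomorphic coordinates, by theorems of F.~Hirzebruch and K.~Kodaira \cite{hk} and of S.-T.~Yau \cite{yau}.

Smooth actions are much less rigid. For example, M.~Kaluba and W.~Politarczyk constructed in \cite{kp} nonlinear smooth actions on projective spaces, which however preserve no symplectic form. J.~Ewing \cite{ewing} and R.~Schultz \cite{schultz} studied smooth actions of prime order on spheres whose fixed sets have nonstandard equivariant normal bundles. On $\RR^{2n}$, Y.~Karshon and F.~Ziltener \cite{kz} obtained nonlinear symplectic actions as cotangent lifts of nonlinear smooth ones. Their construction gives no control at infinity, so it does not produce actions on $\CP^N$.

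In this paper we show that linearization fails already for groups of prime order. Our main result, Theorem~\ref{thm:main}, states that \emph{for every prime $p\geq5$ and every $N\geq19$, the group $\ZZ/p$ has an action on $(\CP^N,\omega)$ by Hamiltonian diffeomorphisms which is not linearizable}. We are not aware of a published example for any finite group.

The action is distinguished from the linear ones by a vector bundle. Along a component of the fixed set, the normal bundle decomposes into eigenbundles, and for a linear action each of these is a sum of line bundles. In our example one component is $\CP^5$ and one eigenbundle is $\Oh(1)\otimes\cR$, where $\cR$ is one of the nontrivial rank two bundles with vanishing Chern classes found by E.~Rees \cite{rees}. In Section~\ref{sec:basics}, we recall these bundles and the homotopy groups of $S^3$ that we use.

In Section~\ref{sec:family}, we construct a family of equivariant diffeomorphisms of $S^{15}$ with a nontrivial derivative in the directions normal to the fixed set. This is an equivariant form of J.~Milnor's plumbing commutator \cite{milnor}, which was used in families by P.~Antonelli, D.~Burghelea and P.~Kahn \cite{abk}.

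Section~\ref{sec:action} contains the symplectic part of the construction. We take the commutator of the cotangent lifts of our diffeomorphisms with the square of the Dehn twist of $T^*S^{15}$. This way of producing compactly supported symplectomorphisms is due to G.~Dimitroglou Rizell and J.~D.~Evans \cite{dre}, whose paper is the closest to ours in technique; see also \cite{cks}. The commutators yield a new action on the product of $T^*S^{15}$ with a symplectic vector space (Proposition~\ref{prop:action}). We embed this product into $\CC^N$ in two ways, and show that at least one of the embeddings gives a nontrivial bundle (Proposition~\ref{prop:embedding}).

Finally, in Section~\ref{sec:main}, we insert the action into a small ball of $\CP^N$, prove the main result and derive some consequences.

\subsection*{Notation}
We fix a prime $p\geq5$ and an integer $N\geq19$, and we let $H\subset\Uni(1)$ be the group of $p$-th roots of unity. By $\CC_k$ we denote $\CC$ with $h\in H$ acting as multiplication by $h^k$. Note that the weights $0,\pm1,\pm2$ are distinct modulo $p$. The unit sphere of a unitary $H$-module $R$ is $S(R)$, and $H$ acts on $\Uni(R)$ by conjugation. We write $Y^H$ for the fixed set of an $H$-space $Y$, and $Y^+$ for the one-point compactification of $Y$.

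We identify $\SU(2)$ with $S^3\subset\CC^2$ by taking the first column of a matrix. The linear action of $\SU(2)$ on $S^3$ then becomes left multiplication.

\section{Basic material on eigenbundles}\label{sec:basics}

\subsection{The eigenbundle of a fixed component}
Let $H$ act symplectically on $(M,\omega)$ and let $Z$ be a component of $M^H$. We denote by $\cN(Z)\subseteq TM|_Z$ the isotypic subbundle belonging to the real representation underlying $\CC_1$. It has a unique complex structure $I$ for which each $h\in H$ acts as multiplication by $h$. The function $u\mapsto\omega(u,Iu)$ is a nondegenerate Hermitian form on $\cN(Z)$, in general indefinite.

\begin{definition}
The \textbf{eigenbundle} $E(Z)$ is a complex subbundle of $\cN(Z)$ of maximal rank on which this form is positive definite.
\end{definition}

The maximal positive subspaces of a Hermitian vector space form a contractible manifold. Hence $E(Z)$ exists and is unique up to isomorphism, and it is an invariant of equivariant symplectomorphisms. If $J$ is an invariant compatible almost complex structure, we can take for $E(Z)$ the subbundle of weight $1$ of $(TM|_Z,J)$.

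\begin{lemma}\label{lem:linear}
Suppose that $H$ preserves a compatible complex structure $J$ on $M$ and that $(M,J)$ is biholomorphic to a projective space. Then $E(Z)$ is a sum of line bundles, for every component $Z$ of $M^H$.
\end{lemma}

\begin{proof}
A projective transformation of finite order is diagonalizable. So $Z$ is the projectivization of an eigenspace, and the weight subbundles of its normal bundle are the tensor products of $\Oh(1)$ with the other eigenspaces.
\end{proof}

\subsection{Rees bundles}
We will use the following classical facts. Assertion~\ref{fact:samelson} is in \cite{samelson,james}; for the homotopy groups and the composition in~\ref{fact:comp}, see \cite[Chapters V and XIII]{toda}.

\begin{proposition}\label{prop:facts}
\leavevmode
\begin{enumerate}[(a)]
\item \label{fact:groups} We have $\pi_i(S^3)\cong\ZZ/2$ for $i=4,5,7,8$, while $\pi_6(S^3)\cong\ZZ/12$ and $\pi_9(S^3)\cong\ZZ/3$.
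\item \label{fact:samelson} The commutator map $S^3\wedge S^3\to S^3$ represents a generator $\gamma$ of $\pi_6(S^3)$.
\item \label{fact:J} The $J$-homomorphism sends the class of the inclusion $\SU(2)\to\mathrm{SO}$ to a generator $\nu$ of the third stable stem $\pi_9(S^6)\cong\pi_{10}(S^7)\cong\ZZ/24$.
\item \label{fact:comp} The composition $\gamma\circ\nu$ generates $\pi_9(S^3)$.
\end{enumerate}
\end{proposition}

\begin{definition}
A \textbf{Rees bundle} is the pull-back, by a map $\CP^5\to S^{10}$ of degree $\pm1$, of the rank two vector bundle associated with a nontrivial principal $\SU(2)$-bundle over $S^{10}$.
\end{definition}

The nontriviality of these bundles is due to Rees \cite{rees}. We include the short argument.

\begin{lemma}\label{lem:rees}
If $\cR$ is a Rees bundle, then $\Oh(1)\otimes\cR$ is not a sum of complex line bundles.
\end{lemma}

\begin{proof}
We first show that $\cR$ is nontrivial as an $\SU(2)$-bundle. The top cell of $\CP^5$ gives an exact sequence of pointed sets
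\[
[\CP^4,S^3]\longrightarrow\pi_9(S^3)\longrightarrow[\CP^5,B\SU(2)],
\]
whose first map is composition with the attaching map $S^9\to\CP^4$. We claim that this first map is zero. Since $\pi_9(S^3)\cong\ZZ/3$, we may localize $S^3$ at the prime $3$.

A map from $\CP^4$ lifts to the $3$-connected cover of the localized sphere, because $H^3(\CP^4)=0$. By Proposition~\ref{prop:facts}\ref{fact:groups}, the first two nonzero homotopy groups of this cover are copies of $\ZZ/3$ in degrees $6$ and $9$. The $k$-invariant relating them lies in $H^{10}(K(\ZZ/3,6);\ZZ/3)$, so it is a multiple of the Steenrod operation $P^1$. If $t$ is the hyperplane class, the obstruction to extending our map over $\CP^5$ is therefore a multiple of $P^1(t^3)=3t^5=0$. This proves the claim.

Now $\Oh(1)\otimes\cR$ has total Chern class $(1+t)^2$. If it were a sum of line bundles, both would be isomorphic to $\Oh(1)$. Then $\cR$ would have a nowhere vanishing section, and its principal $\SU(2)$-bundle would be trivial.
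\end{proof}

\section{A family of diffeomorphisms of the fifteen-sphere}\label{sec:family}

\subsection{Equivariant maps to a unitary group}
The next lemma will be applied three times.

\begin{lemma}\label{lem:cutoff}
Let $R$ be a unitary $H$-module with $R^H=0$, and let $k,l\in\ZZ$. There is a power $q$ of $p$ with the following property. For every positive multiple $e$ of $q$, there exists a smooth $H$-equivariant map
\[
\mu\colon S^3\times R\longrightarrow\Uni(\CC_k^2\oplus\CC_l^2),
\]
where $H$ acts trivially on $S^3$, such that $\mu(x,y)=\diag(x^e,x^{-e})$ for $y$ near $0$, and $\mu(x,y)=1$ for $|y|\geq\frac12$.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the identity component of the topological group of maps $S^3\to\Uni(\CC_k^2\oplus\CC_l^2)$. The group $H$ acts on $\mathcal G$ by automorphisms. The map $f(x)=\diag(x,x\inv)$ is null-homotopic, so it belongs to $\mathcal G$, and it is fixed by $H$.

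Let $EH$ be a contractible free $H$-CW complex. We claim that for every $i\geq0$ there is a power $q$ of $p$ such that the constant maps $f^q$ and $1$ from the $i$-skeleton of $EH$ to $\mathcal G$ are equivariantly homotopic. For $i=0$, take $q=1$. Suppose that $i\geq1$ and that such a homotopy is given on the $(i-1)$-skeleton. It has an obstruction class in the group cohomology $H^i(H;\pi_i(\mathcal G))$, which is killed by $p$. Pointwise multiplication in $\mathcal G$ induces the addition of $\pi_i(\mathcal G)$. Hence the pointwise $p$-th power of the homotopy, which joins $f^{pq}$ to $1$, has vanishing obstruction class. After a modification on the $(i-1)$-cells it extends to the $i$-skeleton. The claim follows.

As $H$ acts freely on $S(R)$, this sphere maps equivariantly to a skeleton of $EH$. We obtain $q$ and an equivariant homotopy $S(R)\times[0,1]\to\mathcal G$ from $f^q$ to $1$. Its $(e/q)$-th power joins $f^e$ to $1$. Placing this homotopy on the shell $\frac18\leq|y|\leq\frac38$, we get a continuous map with the required properties. By equivariant approximation \cite[Chapter VI]{bredon}, we can make it smooth without changing it near $y=0$ or for $|y|\geq\frac12$.
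\end{proof}

\subsection{The family}
We introduce the unitary $H$-modules
\[
B=\CC_0^2\oplus\CC_2^2,\qquad A=\CC_1^2\oplus\CC_2^2,\qquad V=\CC_0^2\oplus\CC_2^{N-17},
\]
whose elements we write as $b=(b_0,b_2)$, $a=(a_1,a_2)$ and $v=(v_0,v_2)$. Put
\[
\Sigma=S(B\oplus A)\cong S^{15}.
\]
Both $\Sigma^H$ and $S(V)^H$ are equal to $S^3$. For a point of $\Sigma$ or of $S(B)$ with $b_0\neq0$, we set $x=b_0/|b_0|\in S^3$. We denote by $K$ the group $\SU(2)$ acting on $B\oplus A$ through the coordinate $a_1$, and trivially on $V$. It commutes with $H$ and fixes $\Sigma^H$ pointwise.

Since $p\neq3$, we can fix a positive integer
\begin{equation}\label{eq:e}
e\equiv2\pmod 3
\end{equation}
which is divisible by as large a power of $p$ as we need. With this exponent, Lemma~\ref{lem:cutoff} provides maps $\mu_1,\mu_2,\mu_3$, from which we define smooth equivariant maps
\begin{align*}
\alpha&\colon S(B)\times\CC_1\to\Uni(A), & \alpha(b,w)&=\mu_1\bigl(x,(b_2,w)\bigr),\\
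\beta&\colon S(V)\times A\to\Uni(B), & \beta(v,a)&=\mu_2\bigl(v_0/|v_0|,(v_2,a)\bigr),\\
\lambda&\colon\Sigma\to\Uni(\CC_0^2\oplus\CC_2^2)\subseteq\Uni(V), & \lambda(b,a)&=\mu_3\bigl(x,(b_2,a)\bigr).
\end{align*}
Each formula has the value $1$ near the locus where it is undefined, and we extend it by $1$ there. The inclusion in the last line uses $N\geq19$. The map $\lambda$ will be needed in Section~\ref{subsec:embeddings}.

\begin{proposition}\label{prop:family}
There is a smooth family of diffeomorphisms $\psi_{v,w}$ of $\Sigma$, indexed by $(v,w)\in S(V)\times\CC_1$, with the following properties.
\begin{enumerate}[(a)]
\item \label{fam:equiv} We have $h\psi_{v,w}h\inv=\psi_{hv,hw}$ for all $h\in H$.
\item \label{fam:trivial} If $|w|\geq\frac12$, then $\psi_{v,w}$ is the identity.
\item \label{fam:local} There are smooth maps $c,c'\colon S^3\times S^3\to\SU(2)$ such that, for $s\in S(V)^H$, we have near $\Sigma^H$
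\[
\psi_{s,0}(b,a_1,a_2)=\bigl(b,\;c(s,x)a_1,\;c'(s,x)a_2\bigr).
\]
\item \label{fam:class} The map $d(s,x)=c(s,1)c(s,x)\inv$ factors through $S^3\wedge S^3$ and represents $m\gamma\in\pi_6(S^3)$, with $m$ prime to $3$.
\end{enumerate}
\end{proposition}

\begin{proof}
On the open subset $\{b\neq0\}$ of $\Sigma$, consider the diffeomorphisms
\[
g_w(b,a)=\bigl(b,\alpha(b/|b|,w)a\bigr),\qquad k_v(b,a)=\bigl(\beta(v,a)b,a\bigr),
\]
and put
\[
\psi_{v,w}=g_w\,k_v\,g_w\inv k_v\inv.
\]
Both $g_w$ and $k_v$ preserve $|a|$, and $k_v$ is the identity where $|a|\geq\frac12$. So $\psi_{v,w}$ is the identity there too, and it extends smoothly to $\Sigma$. Assertion~\ref{fam:equiv} follows from the equivariance of $\alpha$ and $\beta$. Assertion~\ref{fam:trivial} holds because $g_w$ is the identity for $|w|\geq\frac12$.

Near $\Sigma^H$ we have
\[
g_0(b,a)=(b,x^ea_1,x^{-e}a_2),\qquad k_s(b,a)=(s^eb_0,s^{-e}b_2,a).
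\]
This gives~\ref{fam:local}, with
\[
c(s,x)=x^e(s^{-e}x)^{-e}=x^e(x\inv s^e)^e.
\]

In particular $c(1,x)=1$ and $c(s,1)=s^{e^2}$, so $d$ equals $1$ on $S^3\vee S^3$. To find its class, we compute in the group $[S^3\times S^3,S^3]$, viewing $s$ and $x$ as the two projections. Collapsing $S^3\vee S^3$ embeds $\pi_6(S^3)$ in this group, because the top cell of $S^3\times S^3$ splits off after one suspension. The image is central, since its elements have representatives supported in a small ball. By Proposition~\ref{prop:facts}\ref{fact:samelson}, the commutator of $s$ and $x$ is $\gamma$. Consequently
\[
(x\inv s^e)^e=x^{-e}s^{e^2}\gamma^{\pm e\binom e2},
\]
and $d$ represents $\pm e\binom e2\gamma$. By \eqref{eq:e}, the integer $e\binom e2$ is prime to $3$.
\end{proof}

\section{Symplectic actions on a stabilized cotangent bundle}\label{sec:action}

Throughout this section we work on
\[
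U=V\times T^*\Sigma,
\]
which has real dimension $2N$. Its product symplectic form is $\Omega=d\vartheta$, where $\vartheta$ is the sum of $\frac12\omega_V(v,dv)$ and the tautological form of $T^*\Sigma$. We denote by $\rho$ the product action of $H$ on $U$. It preserves $\vartheta$, and its fixed set is
\[
U^H=\CC^2\times T^*S^3.
\]
We abbreviate $\cN(U^H)$ to $\cN$. Since $V$ has no weight $\pm1$, the bundle $\cN$ is tangent to the fibers of $U\to V$. It consists of the directions of $a_1$ and of its conjugate momentum. The group $K$ fixes $U^H$ and acts on $\cN$ by bundle automorphisms.

\subsection{Commutators with the squared Dehn twist}
For $z\in T^*\Sigma$, let $\pr(z)\in\Sigma$ be its base point and $|z|$ its length for the round metric. Choose a smooth function $f\colon[0,\infty)\to\RR$ such that $f'=2\pi$ near $0$ and $f'=0$ on $[1,\infty)$. Let $\tau$ be the time-one map of the Hamiltonian $f(|z|)$, so that $\tau$ moves $z$ a distance $f'(|z|)$ along its geodesic. All geodesics have period $2\pi$. Hence $\tau$ is the identity near the zero section and extends to a compactly supported symplectomorphism of $T^*\Sigma$. It commutes with the isometries of $\Sigma$.

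Let $\Psi_{v,w}$ be the cotangent lift of $\psi_{v,w}$. As in \cite{dre}, we form the commutators
\[
F_{v,w}=\Psi_{v,w}\,\tau\,\Psi_{v,w}\inv\,\tau\inv,\qquad (v,w)\in S(V)\times\CC_1.
\]
They inherit properties \ref{fam:equiv} and \ref{fam:trivial} of Proposition~\ref{prop:family}. As the $\psi_{v,w}$ form a compact family, there is $r>1$ such that all $F_{v,w}$ are the identity on $\{|z|\geq r\}$.

\begin{lemma}\label{lem:derivative}
Let $s\in S(V)^H$. Then $F_{s,0}$ fixes every $z\in T^*S^3$, and its derivative at $z$ acts on $\cN$ as the element
\begin{equation}\label{eq:G}
G(s,z)=c\bigl(s,\pr(z)\bigr)\,c\bigl(s,\pr(\tau\inv z)\bigr)\inv
\end{equation}
of $K$.
\end{lemma}

\begin{proof}
Near $\Sigma^H$ we use the coordinates $x$ and $y=(b_2,a_1,a_2)$, with conjugate momenta $\xi$ and $\eta$. By Proposition~\ref{prop:family}\ref{fam:local}, we have $\psi_{s,0}(x,y)=(x,C(x)y)$ with $C(x)$ orthogonal. Its cotangent lift thus has the form
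\[
(x,y,\xi,\eta)\longmapsto\bigl(x,\;C(x)y,\;\xi+O(|y||\eta|),\;C(x)\eta\bigr).
\]
So $\Psi_{s,0}$ fixes $T^*S^3=\{y=\eta=0\}$ pointwise, and its derivative at $z$ acts on $\cN$ as $c(s,\pr(z))\in K$. The map $\tau$ commutes with $H$ and $K$. Therefore it preserves $T^*S^3$, and its derivative preserves $\cN$ and commutes with $K$. The lemma now follows from the chain rule.
\end{proof}

For $L>0$, put
\[
Q=\{(v,z)\in U\colon |v|\leq L,\ |z|\leq r\}.
\]
The boundary of $Q^H$ maps to $K$ as follows: we take $G(v/L,z)$ on the part $|v|=L$, and $1$ on the part $|z|=r$. Let $\cP$ be the principal $K$-bundle over $(U^H)^+$ obtained by using this map to glue the trivial bundles over $Q^H$ and over the closure of its complement. Up to isomorphism, $\cP$ does not depend on $L$.

\begin{lemma}\label{lem:bottom}
The restriction of $\cP$ to $(\CC^2\times T_1^*S^3)^+\cong S^7$ has clutching class $\pm2m\gamma\in\pi_6(S^3)$.
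\end{lemma}

\begin{proof}
For $z\in T_1^*S^3$ we have $G(s,z)=d(s,\varepsilon(z))$, where
\[
\varepsilon\colon(T_1^*S^3)^+\to S^3,\qquad\varepsilon(z)=\exp\bigl(-f'(|z|)\,z/|z|\bigr).
\]
The map $\varepsilon$ is the pointwise square of $z\mapsto\exp(-\frac12f'(|z|)z/|z|)$. The latter sends each ray onto a meridian from $-1$ to $1$, up to homotopy, and so has degree $\pm1$. Hence $\varepsilon$ has degree $\pm2$. The clutching map is the composition of a collapse map $\partial(D^4\times D^3)\to S^3\wedge S^3$ of degree $\pm1$, the map $\mathrm{id}\wedge\varepsilon$, and $d$. We conclude by Proposition~\ref{prop:family}\ref{fam:class}.
\end{proof}

\subsection{The modified action}
We now spread the family $F_{v,w}$ over a large ball of $V$. As in W.~Thurston's construction of symplectic forms on fibrations \cite{thurston}, the size of the base makes the error terms small.

\begin{proposition}\label{prop:action}
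If $L$ is large enough, there is a diffeomorphism $\Phi$ of $U$ with $\Phi(Q)=Q$ such that the action $\rho'(h)=\Phi\rho(h)\Phi\inv$ has the following properties.
\begin{enumerate}[(a)]
\item \label{act:symp} The action $\rho'$ preserves $\Omega$ and agrees with $\rho$ outside $Q$.
\item \label{act:normal} The restriction of $d\Phi$ to $\cN$ preserves $\Omega$.
\item \label{act:outside} The map $\Phi$ fixes each point $(v,z)\in U^H\setminus Q$. Its derivative there acts on $\cN$ as $G(v/|v|,z)$ if $|v|>L$, and as the identity if $|z|>r$.
\item \label{act:isotopy} Each $\rho'(h)$ is joined to $\rho(h)$ by a path of symplectomorphisms which agree with $\rho(h)$ outside $Q$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a smooth function $\chi\colon[0,\infty)\to[0,1]$ which equals $1$ near $0$ and vanishes on $[1,\infty)$. For $\zeta\in\Uni(1)$, define a diffeomorphism of $U$ by
\[
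F^\zeta(v,z)=\bigl(v,\;F_{v/|v|,\,\zeta\chi(|v|/L)}(z)\bigr).
\]
It is smooth because it is the identity for $v$ near $0$. It preserves $Q$ and is independent of $\zeta$ outside $Q$. Equivariance of the family gives $\rho(h)F^\zeta\rho(h)\inv=F^{h\zeta}$. Put $D^\zeta=F^1(F^\zeta)\inv$, which is supported in $Q$. The action
\[
\sigma(h)=F^1\rho(h)(F^1)\inv=D^h\rho(h)
\]
then agrees with $\rho$ outside $Q$.

Fix a $\rho$-invariant compatible almost complex structure $J$ on $U$ which is the product of the standard one on $V$ with one on $T^*\Sigma$. Each $D^\zeta$ covers the identity of $V$ and is symplectic on the fibers. Its second component depends on $v$ only through $v/L$. It follows that $(D^\zeta)^*\Omega-\Omega=O(1/L)$, uniformly on $U$ and in $\zeta$. We take $L$ so large that all the forms $(D^\zeta)^*\Omega$ tame $J$.

Let $\mathcal C$ be the convex hull of the forms $\sigma(h)^*\Omega$, for $h\in H$. It is stable under $\sigma$. Its elements tame $J$, so they are symplectic, and they agree with $\Omega$ on the fibers of $U\to V$. Let $\Omega'\in\mathcal C$ be the average of the $\sigma(h)^*\Omega$. The difference $\Omega'-\Omega$ has the primitive
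\[
\frac1p\sum_{h\in H}\sigma(h)^*\vartheta-\vartheta,
\]
which is supported in $Q$. Put $\Omega_t=(1-t)\Omega+t\Omega'$. Moser's argument yields an isotopy $m_t$, supported in $Q$ and starting at the identity, such that $m_t^*\Omega_t=\Omega$. We set
\[
\Phi=m_1\inv F^1.
\]

Then $\rho'(h)=m_1\inv\sigma(h)m_1$, and \ref{act:symp} holds because $\sigma$ preserves $\Omega'$. We have $\Phi^*\Omega=(F^1)^*\Omega'$, and this form agrees with $\Omega$ on the fibers. This proves \ref{act:normal}, since $\cN$ is tangent to the fibers. Outside $Q$ we have $\Phi=F^1$, so \ref{act:outside} follows from Lemma~\ref{lem:derivative}.

It remains to prove \ref{act:isotopy}. Join $\rho(h)$ to $\sigma(h)$ by the maps $D^\zeta\rho(h)$, with $\zeta$ running along an arc from $1$ to $h$. Then join $\sigma(h)$ to $\rho'(h)$ by the maps $m_t\inv\sigma(h)m_t$. Every $\phi$ on this path agrees with $\rho(h)$ outside $Q$, and the segment from $\Omega$ to $\phi^*\Omega$ consists of symplectic forms. Indeed, on the first part both ends of the segment tame $J$. On the second part, the segment is the pull-back by $m_t$ of the segment from $\Omega_t$ to $\sigma(h)^*\Omega_t$, which lies in $\mathcal C$.

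Moser's argument, with the primitive $\phi^*\vartheta-\vartheta$, now gives isotopies $n_{\phi,t}$ supported in $Q$ and depending continuously on $\phi$, such that $\phi\, n_{\phi,1}$ is symplectic. If $\phi$ is one of the two ends of the path, then $\phi^*\Omega=\Omega$ and $\phi\, n_{\phi,t}$ is symplectic for all $t$. Concatenating these three paths of symplectomorphisms proves \ref{act:isotopy}.
\end{proof}

\subsection{Two embeddings into a linear space}\label{subsec:embeddings}
Let $W$ be the real $16$-dimensional representation of $H\times K$ underlying $B\oplus A$, and put
\[
X=(W\otimes_\RR\CC)\oplus\CC_0\oplus\CC_2^{N-17}.
\]
This is a unitary representation of $H\times K$ of dimension $N$. As an $H$-module,
\begin{equation}\label{eq:X}
X\cong\CC_0^5\oplus\CC_1^2\oplus\CC_{-1}^2\oplus\CC_2^{N-13}\oplus\CC_{-2}^4.
\end{equation}
The group $K$ acts trivially on $X^H=\CC^5$ and by its standard representation on $\CC_1^2$. An $H$-equivariant open embedding $j\colon U\to X$ identifies $U^H$ with an open subset of $X^H$, and so defines a collapse map
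\[
\theta_j\colon S^{10}=(X^H)^+\longrightarrow(U^H)^+.
\]

\begin{proposition}\label{prop:embedding}
There is an $H$-equivariant open symplectic embedding $j\colon U\to X$, which is $K$-equivariant near $U^H$, such that $\theta_j^*\cP$ is nontrivial.
\end{proposition}

\begin{proof}
We construct two embeddings and show that one of them works. Identify the first summand $\CC_0$ of $V$ with $T^*\RR$. Polar coordinates give a diffeomorphism $\RR\times\Sigma\to W\setminus\{0\}$. Its cotangent lift embeds $\CC_0\times T^*\Sigma$ into $T^*W=W\otimes_\RR\CC$. Taking the product with the remaining summands of $V$, we obtain an $(H\times K)$-equivariant open symplectic embedding $j_0\colon U\to X$.

Next, recall the map $\lambda\colon\Sigma\to\Uni(V)$. For $v\in V$, consider the $1$-form $\eta_v=\frac12\omega_V\bigl(v,(\lambda\inv d\lambda)v\bigr)$ on $\Sigma$, and define
\[
\Lambda(v,z)=\bigl(\lambda(\pr z)v,\;z-\eta_v(\pr z)\bigr).
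\]
The first component changes $\vartheta$ by $\eta_v$ and the second one by $-\eta_v$. Thus $\Lambda$ is a symplectomorphism of $U$. It commutes with $H$ because $\lambda$ is equivariant. It commutes with $K$ near $U^H$ because $\lambda$ depends only on $x$ near $\Sigma^H$. We put $j_1=j_0\Lambda$.

Trivialize $T^*S^3$, so that $U^H=S^3\times\RR^7$ and
\[
(U^H)^+\simeq S^7\vee S^{10},\qquad\pi_{10}\bigl((U^H)^+\bigr)=\pi_{10}(S^7)\oplus\ZZ.
\]
Here $S^7$ is included as the sphere of Lemma~\ref{lem:bottom}, and the retraction onto it comes from the projection $S^3\times\RR^7\to\RR^7$. By the Pontryagin--Thom construction, the first component of $\theta_{j_i}$ is the framed bordism class of the sphere $j_i(S^3\times\{0\})\subset X^H$, with the normal framing given by $j_i$. The second component is $\pm1$, according to the orientation behavior of $j_i$ on $U^H$.

On $U^H$ we have $\Lambda(v,x,\xi)=(x^ev,x,\xi+O(|v|^2))$. Therefore $j_0$ and $j_1$ give the same sphere and the same orientation, and their framings differ by the map $x\mapsto x^e\in\SU(2)\subset\mathrm{SO}(7)$. By Proposition~\ref{prop:facts}\ref{fact:J},
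\[
[\theta_{j_1}]-[\theta_{j_0}]=(\pm e\nu,\,0).
\]
Since $\nu$ is a suspension, Lemma~\ref{lem:bottom} shows that the clutching classes of $\theta_{j_1}^*\cP$ and $\theta_{j_0}^*\cP$ differ by
\[
\pm2me\,(\gamma\circ\nu)\in\pi_9(S^3)\cong\ZZ/3.
\]
This element is nonzero by Proposition~\ref{prop:facts}\ref{fact:comp}, because $2me$ is prime to $3$. Hence at least one of the two bundles is nontrivial.
\end{proof}

\section{Nonlinearizable actions on projective space}\label{sec:main}

We write $\CP^N=\mathbb P(\CC_0\oplus X)$, with $X$ as in \eqref{eq:X}, and we denote by $o$ the origin of the affine chart $X$. The group $H\times K$ acts linearly on $\CP^N$. The component of the fixed set of $H$ containing $o$ is $Z=\mathbb P(\CC_0\oplus X^H)=\CP^5$. Its eigenbundle is
\[
E(Z)=\Oh(1)\otimes\CC^2,
\]
on which $K$ acts through the second factor.

\begin{theorem}\label{thm:main}
Let $p\geq5$ be a prime, let $N\geq19$, and let $O$ be a neighborhood of $o$ in $\CP^N$. There is an action of $H\cong\ZZ/p$ on $(\CP^N,\omega)$ by Hamiltonian diffeomorphisms such that:
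\begin{enumerate}[(a)]
\item it agrees with the linear action outside $O$;
\item its fixed set has a component $Z'\cong\CP^5$ with $E(Z')\cong\Oh(1)\otimes\cR$, where $\cR$ is a Rees bundle.
\end{enumerate}
This action is not linearizable. In particular, its generator is a Hamiltonian diffeomorphism of order $p$ which no symplectomorphism conjugates into $\PU(N+1)$.
\end{theorem}

\begin{proof}
Let $Q$, $\Phi$ and $\rho'$ be as in Proposition~\ref{prop:action}, and let $j$ be as in Proposition~\ref{prop:embedding}. A small ball about $0$ in $X$ is $\Uni(X)$-equivariantly symplectomorphic to a ball about $o$ contained in $O$. A homothety of $X$ takes the compact set $j(Q)$ into the first ball. In this way we identify a neighborhood of $Q$ in $U$ with an open subset of $O$. The identification is $H$-equivariant, it is $K$-equivariant near $U^H$, and it multiplies the symplectic form by a positive constant.

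We let $H$ act by $\rho'$ on this open subset and linearly outside $Q$. By Proposition~\ref{prop:action}\ref{act:symp}, this is a symplectic action on $(\CP^N,\omega)$ satisfying (a). By part~\ref{act:isotopy} of the same proposition, its elements are symplectically isotopic to elements of the connected group $\PU(N+1)$. They are Hamiltonian because $H^1(\CP^N;\RR)=0$.

Note that $Z\cap Q=Q^H$. Define $\iota\colon Z\to\CP^N$ to be $\Phi$ on $Q^H$ and the inclusion elsewhere. By Proposition~\ref{prop:action}\ref{act:outside}, this is a smooth embedding. Its image is a component $Z'$ of the fixed set of the new action.

We now determine $E(Z')$. Over $Z\setminus Q$ we take the subbundle $E(Z)$, and over $\Phi(Q^H)$ we take $d\Phi(E(Z))$. The latter is a maximal positive subbundle of $\cN(Z')$, since $d\Phi$ intertwines the two actions and is symplectic on $\cN$ by Proposition~\ref{prop:action}\ref{act:normal}. On $U^H\setminus Q$, the map $d\Phi$ acts on $\cN$ by elements of $K$, and these preserve $E(Z)$. So the two pieces fit together to form $E(Z')$.

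It follows that $\iota^*E(Z')$ is obtained from $\Oh(1)\otimes\CC^2$ by cutting along $\partial Q^H$ and regluing the second factor with the clutching map of $\cP$. In other words $\iota^*E(Z')\cong\Oh(1)\otimes\cR$, where $\cR$ is the rank two bundle on $Z$ defined by this clutching map. Since $Q^H$ lies in a ball of $Z$, the bundle $\cR$ is the pull-back, by the map to $S^{10}$ collapsing the complement of the ball, of the vector bundle associated with $\theta_j^*\cP$. By Proposition~\ref{prop:embedding}, it is a Rees bundle. This proves (b).

Finally, $E(Z')$ is not a sum of line bundles, by Lemma~\ref{lem:rees}. Lemma~\ref{lem:linear} then shows that the action is not linearizable.
\end{proof}

\begin{corollary}
The action of Theorem~\ref{thm:main} preserves no integrable complex structure compatible with $\omega$.
\end{corollary}

\begin{proof}
A compact K\"ahler manifold diffeomorphic to $\CP^N$ is biholomorphic to $\CP^N$ \cite{hk,yau}. So Lemmas~\ref{lem:linear} and~\ref{lem:rees} apply again.
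\end{proof}

\begin{corollary}
Let $p\geq5$ be a prime and let $N\geq19$.
\begin{enumerate}[(a)]
\item The linear action of $\ZZ/p$ on $\mathbb P(\CC_0\oplus X)$ is a $C^0$-limit of symplectic actions which are not linearizable.
\item There is a symplectic action of $\ZZ/p$ on the standard ball of dimension $2N$ which agrees with a linear action near the boundary, but is not conjugate to it by any symplectomorphism that is the identity near the boundary.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), let $O$ run through invariant balls shrinking to $o$. For (b), restrict the action of Theorem~\ref{thm:main} to the ball used in its proof. A conjugating symplectomorphism as in the statement would extend by the identity to $\CP^N$ and linearize the action there.
\end{proof}

\begin{remark}
\leavevmode
\begin{enumerate}[(a)]
\item The construction needs two nonisomorphic nontrivial real irreducible representations of $H$, and it detects a class of order $3$. It does not cover the primes $2$ and $3$, and it says nothing about $N\leq18$.
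\item The definition of $E(Z')$ involves the symplectic form. We do not decide whether our actions are conjugate to linear ones by diffeomorphisms that are not symplectic.
\end{enumerate}
\end{remark}

\end{document}
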